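\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[A short count of rationals in Cantor sets]
{A short proof of a power saving for rationals in missing-digit Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{diophantine approximation, missing digits, trigonometric majorants}

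\begin{abstract}
We show that a proper missing-digit set contains $O(T^{1+\eps})$ rationals
of height at most $T$. The proof takes about a page, and uses only the
Fej\'er kernel, Parseval's identity and the divisor bound. The result
contains the counting theorem of Chow, Varj\'u and Yu, with a better
exponent, and applies also to the middle-third Cantor set. Their theorem on
intrinsic approximation follows in a stronger form.

By a separate argument, we reprove their theorem on extrinsic approximation
without the aid of a computer.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns rationals that lie in, or close to, a Cantor set defined
by digit restrictions. Fix an integer $b\ge3$ and a set
$D\subset\{0,\ldots,b-1\}$ with $2\le\#D\le b-1$. The associated
\emph{(proper) missing-digit set} is
\[
K=K_{b,D}=\Big\{\sum_{j\ge1}d_jb^{-j}: d_j\in D\text{ for all }j\Big\}.
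\]
Choosing the digits $d_j$ independently and uniformly from $D$ defines the
\emph{natural measure} $\nu$ on $K$. It is classical that $K$ has Hausdorff
dimension
\[
\kappa=\frac{\log\#D}{\log b},
\]
and that an interval of length $r$ has $\nu$-measure $O(r^\kappa)$.

The principal result is Theorem \ref{counting}. Together with Theorems
\ref{intrinsic} and \ref{extrinsic}, it covers all three main theorems of
Chow, Varj\'u and Yu \cite{CVY}.

\subsection*{Notation}
The symbols $\ll$, $\gg$, $\asymp$ and $O(\cdot)$ have their usual meanings,
and implied constants may depend on $b$ and on exponents that have been
fixed. We put $e(x)=e^{2\pi ix}$, and write $\|x\|$ for the distance from
$x$ to $\Z$ and $|I|$ for the length of an interval $I$. The number of
positive divisors of an integer $\xi\ne0$ is $\tau(\xi)$. The \emph{divisor
bound} states that $\tau(\xi)\ll_\eps|\xi|^\eps$ for every $\eps>0$.

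\subsection{Counting rationals and intrinsic approximation}

Let $\cN_K(T)$ be the number of rationals in $K$ whose denominator is at most
$T$. Broderick, Fishman and Reich \cite{BFR} predicted its growth for the
middle-third Cantor set $K_{3,\{0,2\}}$. The general form of their prediction
reads as follows, see \cite{CVY,RSTW}.

\begin{conj}\label{conjecture}
For every $\eps>0$, one has $\cN_K(T)\ll T^{\kappa+\eps}$.
\end{conj}

The rationals being counted are $T^{-2}$-separated, so
$\cN_K(T)\ll T^{2\kappa}$, see \cite{Sch}. Chow, Varj\'u and Yu
\cite[Theorem 1.2]{CVY} improved this to
\begin{equation}\label{saving}
\cN_K(T)\ll T^{2\kappa-\varrho},
\end{equation}
with an effective $\varrho>0$, when $b\ge5$ and $\#D=b-1$, and when $b=4$ and
$D$ is $\{0,1,2\}$ or $\{1,2,3\}$. Their method requires $\nu$ to have Fourier
$\ell^1$ dimension greater than $1/2$. They check this by computer for
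$b\le111$, and they show that it fails for the middle-third Cantor set. The
method was carried to higher dimensions by Chow and Yu \cite{CY}.

Another route to \eqref{saving} is through the deep equidistribution theorem
of B\'enard, He and Zhang \cite{BHZ}. A small saving for every $K$ can be read
off from the covering estimate that Chen \cite[\S3]{Chen} derives from it.

We prove the following by elementary means.

\begin{thm}[Main Theorem]\label{counting}
Let $K=K_{b,D}$ be a proper missing-digit set, and let $\eps>0$. For $T\ge1$,
we have
\[
\cN_K(T)\le\#\{(p,q)\in\Z\times\N: q\le T,\ p/q\in K\}\ll T^{1+\eps}.
\]
The implied constant is effective, and depends only on $b$ and $\eps$. In
particular, \eqref{saving} holds for every $\varrho<2\kappa-1$.
\end{thm}

If $b\ge4$ and $\#D=b-1$, then $(b-1)^4>b^3$, so $\kappa>3/4$. Hence
\eqref{saving} holds with $\varrho=1/2$ in every case treated in \cite{CVY}.
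With one digit missing, the exponent $1$ is within $O(1/(b\log b))$ of the
exponent in Conjecture \ref{conjecture}. For $\kappa\le1/2$, on the other
hand, the theorem does not improve on $\cN_K(T)\ll T^{2\kappa}$.

For $E\subset\R$ and $\alpha\ge1$, let $W_E(\alpha)$ be the set of $x\in\R$
such that
\[
|x-p/q|<q^{-\alpha}\quad\text{and}\quad p/q\in E
\]
for infinitely many $(p,q)\in\Z\times\N$. It is conjectured \cite{BFR} that
$W_K(\alpha)$ is $\nu$-null for all $\alpha>1$. Weiss \cite{Weiss} dealt with
$\alpha>2$, and \cite[Theorem 1.4]{CVY} reaches some $\alpha=2-\varrho<2$ for
the sets listed after \eqref{saving}.

\begin{thm}\label{intrinsic}
Let $K$ be a proper missing-digit set. If $\alpha>1/\kappa$, then
$\nu(W_K(\alpha))=0$.
\end{thm}

Thus $\varrho=1/2$ is admissible in \cite[Theorem 1.4]{CVY} as well.

\subsection{Extrinsic approximation}

When the approximating rationals are unrestricted, a conjecture of Bugeaud and
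Durand \cite{BD}, extended to missing-digit sets, predicts that
\begin{equation}\label{BDformula}
\dimH(W_\R(\alpha)\cap K)=\frac2\alpha+\kappa-1
\end{equation}
for $\alpha\ge2$ close to $2$. Yu \cite{Yu} proved this for very large bases
with few missing digits. The third main theorem of \cite{CVY} is the following
statement, obtained there with computer assistance.

\begin{thm}[Chow, Varj\'u and Yu]\label{extrinsic}
Suppose that $b\ge7$ and $\#D=b-1$. Then \eqref{BDformula} holds for
$2\le\alpha<2+\varrho$, where $\varrho>0$ is an explicit function of $b$.
Consequently, the set $K\cap\bigcup_{\alpha>2}W_\R(\alpha)$ has Hausdorff
dimension $\kappa$.
\end{thm}

Using the work of B\'enard, He and Zhang, Chen \cite{Chen} and He and Liao
\cite{HL} have since established such results for general self-similar sets
with the open set condition. We give a self-contained proof of
Theorem \ref{extrinsic} that can be checked by hand.

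\subsection{Organisation}
In \S\ref{s:tools}, we state two Fourier-analytic propositions and describe
where the ideas come from. Theorems \ref{counting} and \ref{intrinsic} are
proved in full in \S\ref{s:in}. The last two sections serve only
Theorem \ref{extrinsic}: we reduce it to the second proposition in
\S\ref{s:near}, and prove that proposition in \S\ref{s:bound}.

\section{Fourier \texorpdfstring{$\ell^1$}{l1} norms and their applications}
\label{s:tools}

For a trigonometric polynomial $f(x)=\sum_{\xi\in\Z}\hat f(\xi)e(\xi x)$, let
$\deg f$ be the largest $|\xi|$ with $\hat f(\xi)\ne0$, and put
\[
\|f\|_A=\sum_{\xi\in\Z}|\hat f(\xi)|.
\]
This norm satisfies $\|fg\|_A\le\|f\|_A\|g\|_A$. It is unchanged when $f(x)$
is replaced by $f(nx)$ with $n\in\N$.

\begin{prop}\label{majorant}
Let $K=K_{b,D}$ be a proper missing-digit set, and put $H=16b^4$. For all
$m,k\in\N$, there is a trigonometric polynomial $F$ such that $F\ge0$ on $\R$,
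$F\ge1$ on $K$, and
\[
\hat F(0)\le(H/m)^k,\qquad\|F\|_A\le H^k,\qquad\deg F<b^{4mk}.
\]
\end{prop}

To deduce Theorem \ref{counting}, we sum $F$ over fractions and apply the
divisor bound. That step is taken from \cite{CVY,Yu}, where the role of $F$ is
in effect played by a smoothing of $\nu$. The new ingredient is the choice of
$F$. Increasing $m$ lowers the mean of $F$ and leaves the bound for $\|F\|_A$
as it was. The price is a larger degree, which is harmless because the degree
enters only through the divisor bound.

We build $F$ from the dilates $h(b^jx)$ of a single function $h$ that detects
a gap in $K$. The use of such dilates goes back to Rajchman's work on sets of
uniqueness, see \cite[Chapter IX]{Zyg}.

Theorem \ref{extrinsic} does require information about
$\hat\nu(y)=\int e(-yx)\dd\nu(x)$.

\begin{prop}\label{lone}
Suppose that $b\ge7$ and $\#D=b-1$, and put
\[
M=0.432(b+3),\qquad v=\kappa-\frac{\log M}{2\log b}.
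\]
Then $v<1$ and $\kappa v>1/2$. For all $y\in\R$ and all integers $n\ge0$, we
have
\begin{equation}\label{lonebound}
\sum_{\xi=0}^{b^n-1}|\hat\nu(y+\xi)|\le2b^{n(1-v)}.
\end{equation}
\end{prop}

The criterion $\kappa v>1/2$ for \eqref{BDformula} is due to Yu
\cite[Theorem 9.5]{Yu}, and \S\ref{s:near} is a proof of his criterion in the
form that we need. Transfer operators are a standard tool for sums such as
\eqref{lonebound}, see for instance \cite{FM}. What removes the computation of
\cite{CVY} is a weighted Cauchy--Schwarz inequality, after which the operator
can be evaluated exactly.

\section{Rationals in missing-digit sets}\label{s:in}

\subsection{From majorants to counting}

\begin{proof}[Proof of Theorem \ref{counting}]
We may suppose that $\eps\le1$. Put $m=\lceil H^{2/\eps}\rceil\ge b$, and
choose $k\in\N$ with $T\le m^k\le mT$. Then $H^k\le(mT)^{\eps/2}$, so the
polynomial in Proposition \ref{majorant} satisfies
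\[
\hat F(0)\ll T^{\eps/2-1},\qquad\|F\|_A\ll T^{\eps/2},\qquad
\deg F<(mT)^{4m}.
\]
Since $m$ does not depend on $T$, the divisor bound gives
$\tau(\xi)\ll T^{\eps/2}$ for $0<|\xi|\le\deg F$. For each $q\in\N$, we have
\[
\#\{p\in\Z:p/q\in K\}\le1+\sum_{p=0}^{q-1}F(p/q)
=1+q\sum_{\xi\in q\Z}\hat F(\xi).
\]
The sum of the right-hand side over $q\le T$ is at most
\[
T+T^2\hat F(0)+T\sum_{\xi\ne0}\tau(\xi)|\hat F(\xi)|\ll T^{1+\eps}.\qedhere
\]
\end{proof}

\subsection{Constructing the majorant}

\begin{proof}[Proof of Proposition \ref{majorant}]
Let $a$ be a missing digit, and put $c=(a+1/2)/b$. Then $\|x-c\|\ge1/(2b)$ for
all $x\in K$. With $n=2b^2$, the Fej\'er kernel
\[
\Phi(x)=\sum_{|\xi|<n}\Big(1-\frac{|\xi|}n\Big)e(\xi x)
=\frac1n\Big(\frac{\sin\pi nx}{\sin\pi x}\Big)^2\le\frac1{4n\|x\|^2}
\]
therefore satisfies $\Phi(x-c)\le1/2$ on $K$. So the real trigonometric
polynomial $h(x)=2-2\Phi(x-c)$ is at least $1$ on $K$, and
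\[
\hat h(0)=0,\qquad\|h\|_A^2=4(n-1)^2\le H,\qquad\deg h<b^3.
\]
Put $B=b^{4m}$, and define
\[
f(x)=\Big(\frac1m\sum_{j=0}^{m-1}h(b^{3j}x)\Big)^2,\qquad
F(x)=\prod_{i=0}^{k-1}f(B^ix).
\]
Plainly $F\ge0$ on $\R$, and $\|F\|_A\le\|h\|_A^{2k}\le H^k$. As
$bK\subset K+\Z$, we have $h(b^jx)\ge1$ for all $x\in K$ and $j\ge0$, whence
$F\ge1$ on $K$. Moreover $\deg f<2b^{3m}\le B$, so
\[
\deg F\le(B-1)(1+B+\cdots+B^{k-1})<B^k.
\]

It remains to estimate $\hat F(0)$. The frequencies of $h(b^{3j}x)$ satisfy
$b^{3j}\le|\xi|<b^{3j+3}$, so these $m$ functions are orthogonal on $[0,1]$.
By Parseval's identity,
\[
\hat f(0)=\frac1m\sum_\xi|\hat h(\xi)|^2\le\frac Hm.
\]
Finally, if $\xi_0+\xi_1B+\cdots+\xi_{k-1}B^{k-1}=0$ for integers $|\xi_i|<B$,
then reduction modulo $B$ shows successively that every $\xi_i$ vanishes.
Expanding the product that defines $F$, we conclude that
$\hat F(0)=\hat f(0)^k\le(H/m)^k$.
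\end{proof}

Theorem \ref{counting} is now proved.

\subsection{From counting to intrinsic approximation}

\begin{proof}[Proof of Theorem \ref{intrinsic}]
Take $0<\eps<\alpha\kappa-1$. Splitting the denominators into dyadic ranges and
applying Theorem \ref{counting}, we find that
\[
\sum_{(p,q):\,p/q\in K}\nu\big(\{x:|x-p/q|<q^{-\alpha}\}\big)
\ll\sum_{n\ge0}2^{n(1+\eps)}2^{-n\alpha\kappa}<\infty.
\]
The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{remark}
As in \cite{CVY}, both theorems remain true for any translate $K+y$, equipped
with the translated measure. One simply uses $F(x-y)$ in place of $F(x)$, and
the constants do not depend on $y$.
\end{remark}

\section{Rationals near missing-digit sets}\label{s:near}

Here we deduce Theorem \ref{extrinsic} from Proposition \ref{lone}, with
\[
\varrho=\frac1{1-\kappa v}-2>0.
\]
The case $\alpha=2$ follows from Dirichlet's theorem, and the last assertion of
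the theorem follows from \eqref{BDformula} on letting $\alpha\to2^+$. We
therefore fix $\alpha\in(2,2+\varrho)$ and put $s=2/\alpha+\kappa-1$. Then
\begin{equation}\label{range}
\alpha(1-\kappa)<\alpha(1-\kappa v)<1,\qquad0<s<\kappa.
\end{equation}

A \emph{cylinder of level $n$} is an interval $I=[x_I,x_I+b^{-n}]$, where
$x_I=\sum_{j=1}^nd_jb^{-j}$ with all $d_j\in D$. Let $\nu_I$ be the image of
$\nu$ under $x\mapsto x_I+|I|x$. Given a large integer $N$, we write
\[
\delta=b^{-N},\qquad Q=\delta^{-1/\alpha},\qquad\text{so that}\qquad
Q^2\delta^{1-\kappa}=\delta^{-s}.
\]
Each cylinder of level $N$ inside $I$ has $\nu_I$-measure $(\delta/|I|)^\kappa$.

\subsection{Local counting}

Let $\phi:\R\to[0,1]$ be smooth and compactly supported, and let
$\cQ\subset\N\cap[1,bQ]$. Define
\[
\Psi(x)=\sum_{q\in\cQ}\sum_{p\in\Z}\phi\Big(\frac{x-p/q}\delta\Big).
\]

\begin{lem}\label{local}
There exists $\eta>0$ such that, for every cylinder $I$ with
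$|I|\ge\delta^{1-\kappa}$,
\[
\int\Psi\dd\nu_I=\hat\phi(0)\,\delta\sum_{q\in\cQ}q+O_\phi(\delta Q^{2-\eta}).
\]
\end{lem}

\begin{proof}
Put $r=|I|$. By Poisson summation,
\[
\Psi(x)=\delta\sum_{q\in\cQ}q\sum_{\xi\in q\Z}\hat\phi(\delta\xi)e(\xi x).
\]
The frequency $\xi=0$ gives the main term. The others contribute
\begin{equation}\label{error}
\ll\delta Q\sum_{\xi\ge1}\tau(\xi)\,|\hat\phi(\delta\xi)|\,|\hat\nu(r\xi)|.
\end{equation}
For $j\in\N$, consider the block of integers $(j-1)/\delta<\xi\le j/\delta$.
On it, we have $\tau(\xi)|\hat\phi(\delta\xi)|\ll\delta^{-\eps}j^{-2}$ for any
fixed $\eps>0$. The block is a union of $1/r$ progressions of step $1/r$ and
length $r/\delta$. By \eqref{lonebound}, the sum of $|\hat\nu(r\xi)|$ over the
block is at most
\[
2r^{-1}(r/\delta)^{1-v}=2r^{-v}\delta^{v-1}\le2\delta^{\kappa v-1}.
\]
Hence \eqref{error} is $O(\delta Q^{1+\alpha(1-\kappa v+\eps)})$. In view of
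\eqref{range}, this suffices if $\eps$ is small.
\end{proof}

Let $\cQ_0$ be the set of primes in $(Q/4,Q/2]$, and put
$R=\{p/q:p\in\Z,\ q\in\cQ_0\}$. The points of $R$ are $4Q^{-2}$-separated, and
each non-integer in $R$ arises from just one pair $(p,q)$. Call a cylinder of
level $N$ \emph{good} if its distance to $R$ is at most $\delta$. Every point
$x$ of a good cylinder satisfies
\begin{equation}\label{goodapprox}
|x-p/q|\le2\delta<q^{-\alpha}\qquad\text{for some }p\in\Z,\ q\in\cQ_0.
\end{equation}
Write $G(I)$ for the number of good cylinders contained in a cylinder $I$.

\begin{lem}\label{good}
The following hold, with implied constants independent of $I$ and $N$.
\begin{enumerate}[(a)]
\item If $|I|\ge\delta^{1-\kappa}$, then $G(I)\ll|I|^\kappa\delta^{-s}/\log Q$.
\item If $N$ is large in terms of $I$, then
$G(I)\gg|I|^\kappa\delta^{-s}/\log Q$.
\item If $\delta\le|I|\le\delta^{1-\kappa}$, then $G(I)\ll(|I|/\delta)^s$.
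\end{enumerate}
\end{lem}

\begin{proof}
Take $\cQ=\cQ_0$, and fix $\phi\ne0$. In cases (a) and (b), Lemma \ref{local}
and Chebyshev's estimates give
\begin{equation}\label{mean}
\int\Psi\dd\nu_I\asymp\frac{\delta Q^2}{\log Q}=\frac{\delta^{\kappa-s}}{\log Q}.
\end{equation}
For (a), let $\phi=1$ on $[-2,2]$. Then $\Psi\ge1$ on each good cylinder, so
the integral is at least $G(I)(\delta/|I|)^\kappa$.

For (b), let $\phi$ be supported in $[-1,1]$. The terms of $\Psi$ with
$p/q\notin\Z$ have disjoint supports, and they vanish on every cylinder of
level $N$ that is not good. They therefore contribute at most
$G(I)(\delta/|I|)^\kappa$ to the integral. The terms with $p/q\in\Z$ contribute
$O(Q(\delta/|I|)^\kappa)$. As $\alpha(1-\kappa)<1$, this is negligible in
comparison with \eqref{mean} when $I$ is fixed and $N\to\infty$.

For (c), the separation of $R$ shows that a cylinder of length at most $Q^{-2}$
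contains $O(1)$ good cylinders. Hence $G(I)\ll1+(|I|Q^2)^\kappa$. Here
$1\le(|I|/\delta)^s$, and
\[
(|I|Q^2)^\kappa\le|I|^s\,\delta^{(1-\kappa)(\kappa-s)}\,
\delta^{\kappa(\kappa-s-1)}=(|I|/\delta)^s.\qedhere
\]
\end{proof}

\subsection{From local counting to Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{extrinsic}]
For the upper bound, take $\cQ=\N\cap[Q,bQ]$, and let $\phi=1$ on $[-2,2]$. If
$x\in W_\R(\alpha)\cap K$ then, for infinitely many $N$, the point $x$ lies in
a cylinder of level $N$ on which $\Psi\ge1$. By Lemma \ref{local} with
$I=[0,1]$, there are $O(\delta^{1-\kappa}Q^2)=O(b^{Ns})$ such cylinders. Since
$\sum_Nb^{Ns}b^{-Nt}$ converges for $t>s$, we obtain
$\dimH(W_\R(\alpha)\cap K)\le s$.

For the lower bound, fix $\sigma\in(0,s)$. We construct families $\cE_k$ of
cylinders of level $N_k$, with masses $\mu(J)\le|J|^\sigma$ for $J\in\cE_k$.
Start with $N_0=0$, $\cE_0=\{[0,1]\}$ and $\mu([0,1])=1$. Given $\cE_k$, choose
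$N=N_{k+1}$ sufficiently large, and share the mass of each $J\in\cE_k$ equally
among the good cylinders inside $J$. These good cylinders form $\cE_{k+1}$.

Let $I\subset J\in\cE_k$ be a cylinder of level at most $N$, so that
$\mu(I)=\mu(J)G(I)/G(J)$. If $|I|\ge\delta^{1-\kappa}$, then parts (a) and (b)
of Lemma \ref{good} give
\[
\mu(I)\ll|J|^\sigma(|I|/|J|)^\kappa\le|I|^\sigma,
\]
with an implied constant independent of $k$. If $|I|<\delta^{1-\kappa}$, then
parts (b) and (c) give
\[
\mu(I)\ll|J|^{-\kappa}|I|^s\log Q
\le|I|^\sigma\cdot|J|^{-\kappa}\delta^{(1-\kappa)(s-\sigma)}\log Q,
\]
so $\mu(I)\le|I|^\sigma$ once $N$ is large enough. The second case includes the
members of $\cE_{k+1}$, and so the construction continues.

These masses define a probability measure $\mu$ on $K$, which is carried by
$W_\R(\alpha)$ because of \eqref{goodapprox}. It satisfies $\mu(I)\ll|I|^\sigma$
for all cylinders, and hence for all intervals. The mass distribution principle
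gives $\dimH(W_\R(\alpha)\cap K)\ge\sigma$, and we let $\sigma\to s$.
\end{proof}

\section{An analytic bound for \texorpdfstring{$b\ge7$}{b at least 7}}
\label{s:bound}

It remains to prove Proposition \ref{lone}. Let
$D=\{0,\ldots,b-1\}\setminus\{a\}$, where $b\ge7$, and put
\[
P(x)=\Big|\sum_{d\in D}e(dx)\Big|,\qquad w(x)=|5-2e(x)|^2=29-20\cos2\pi x.
\]
For a $1$-periodic function $g\ge0$, define a positive operator on $1$-periodic
functions by
\[
L_gu(y)=\frac1b\sum_{i=0}^{b-1}(gu)\Big(\frac{y+i}b\Big).
\]
If $gu$ has an absolutely convergent Fourier series $\sum_\xi c_\xi e(\xi x)$,
then $L_gu(y)=\sum_\xi c_{b\xi}e(\xi y)$. By induction on $n$, we also have
\begin{equation}\label{iterate}
L_g^n1(y)=b^{-n}\sum_{\xi=0}^{b^n-1}\prod_{j=1}^ng\Big(\frac{y+\xi}{b^j}\Big).
\end{equation}

\begin{lem}\label{operators}
For $n\ge0$, we have $L_{1/w}^n1\le0.048^n$ and $L_{wP^2}^n1\le2(9b+27)^n$.
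\end{lem}

\begin{proof}
The Poisson kernel expansion
$1/w(x)=\frac1{21}\sum_\xi(2/5)^{|\xi|}e(\xi x)$ shows that
\[
L_{1/w}1\le\frac1{21}\cdot\frac{1+(2/5)^7}{1-(2/5)^7}<0.048,
\]
and the first bound follows by iteration.

For the second, put $u(x)=7-2\cos2\pi x$. Since $5\le u\le9$, it is enough to
show that
\begin{equation}\label{super}
L_{wP^2}u\le(9b+27)u.
\end{equation}
We have
\[
w(x)u(x)=223-198\cos2\pi x+20\cos4\pi x,\qquad
P(x)^2=\sum_{|j|<b}r_je(jx),
\]
where $r_j$ counts the pairs $(d,d')\in D^2$ with $d-d'=j$. The only multiples
of $b$ that can occur as frequencies of $wuP^2$ are $0$ and $\pm b$. Writing
$t=\cos2\pi y$, we obtain
\[
L_{wP^2}u(y)=223r_0-198r_1+20r_2+(20r_{b-2}-198r_{b-1})t.
\]
Replacing $a$ by $b-1-a$ does not change $P$, so we may suppose that
$a\le(b-1)/2$. Then $r_0=b-1$, and there are three cases:
\[
\begin{array}{c|cccc|l}
 &r_1&r_2&r_{b-2}&r_{b-1}&L_{wP^2}u(y)\\ \hline
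a=0&b-2&b-3&1&0&45b+113+20t\\
a=1&b-3&b-3&1&1&45b+311-178t\\
a\ge2&b-3&b-4&2&1&45b+291-158t
\end{array}
\]
Both sides of \eqref{super} are affine functions of $t$, so we need only check
$t=\pm1$. At $t=1$, the inequality reads $45b+133\le45b+135$ in each case. At
$t=-1$, it follows from $45b+489\le81b+243$, which holds because $b\ge7$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lone}]
By the independence of the digits,
\[
|\hat\nu(y)|=\prod_{j\ge1}\frac{P(y/b^j)}{b-1},
\]
and each factor is at most $1$. We keep the first $n$ factors, and write
$P=(wP^2)^{1/2}w^{-1/2}$. By the Cauchy--Schwarz inequality, \eqref{iterate}
and Lemma \ref{operators},
\begin{align*}
\sum_{\xi=0}^{b^n-1}|\hat\nu(y+\xi)|
&\le\Big(\frac b{b-1}\Big)^n\big(L_{wP^2}^n1(y)\cdot L_{1/w}^n1(y)\big)^{1/2}\\
&\le2\Big(\frac{b\sqrt M}{b-1}\Big)^n=2b^{n(1-v)}.
\end{align*}
This proves \eqref{lonebound}. As $M>1$, we have $v<\kappa<1$.

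The inequality $\kappa v>1/2$ is equivalent to $M<b^{2\kappa-1/\kappa}$. We use
the identity $1/\kappa=2-\kappa+(1-\kappa)^2/\kappa$, together with the bounds
$\log(b/(b-1))<1/6$ and $\log(b-1)>5/3$, to see that
\[
b^{2\kappa-1/\kappa}
=\frac{(b-1)^3}{b^2}\exp\Big(-\frac{\log^2(b/(b-1))}{\log(b-1)}\Big)
\ge\Big(\frac67\Big)^3\cdot\frac{59}{60}\,b>0.619b.
\]
On the other hand, $M\le0.432\cdot10b/7<0.618b$, and the proposition follows.
\end{proof}

\end{document}
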